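\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Zg}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Ziggurats, planar networks, and $L$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the double branched cover of an almost alternating link, if irreducible, carries a cooriented taut foliation exactly when it is not an $L$-space. This is the foliation half of the $L$-space conjecture for a class that contains the covers of all Montesinos links, the covers of all links of Turaev genus one, and hyperbolic manifolds of arbitrarily large volume. Both properties are decided by the integer solutions of an approximate Ohm's law on the Tait graph, which extends the Jankins--Neumann inequality to planar networks. We extract such a solution from the Turaev torsion, turn it into a foliation by playing billiards in a tiled rectangle, and conclude using the convexity of the foliation ziggurats of Massoni and Zung.
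\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

A rational homology sphere $Y$ is an \textbf{$L$-space} if $\widehat{HF}(Y;\Z)$ is free of rank $|H_1(Y)|$. An $L$-space carries no cooriented taut foliation \cite{OS04,Bow,KR}. The $L$-space conjecture \cite{BGW,Juh} predicts the converse for irreducible manifolds, together with a third equivalent condition, the left-orderability of $\pi_1(Y)$. This converse asks for a geometric object given only an inequality between ranks.

\begin{question}\label{q:main}
How can one read off a taut foliation from the Floer homology of a non-$L$-space?
\end{question}

For Seifert manifolds the answer is arithmetic. Horizontal foliations are governed by an inequality in integers \cite{EHN,JN,Nai}, and the same inequality detects $L$-spaces \cite{LS}. The conjecture was then established for all graph manifolds \cite{BC,HRRW}.

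Massoni and Zung \cite{MZ} showed that much of this structure survives for a general nonwandering flow on a manifold with toroidal boundary. The boundary multislopes of the foliations transverse to the flow form a staircase-shaped set, its \textbf{ziggurat}. Their computations for a two-bridge link suggest that the non-$L$-space fillings should be covered by the ziggurats of several flows. We prove such a statement for an infinite family of manifolds indexed by planar graphs, and answer Question~\ref{q:main} for their fillings.

\subsection{Double branched covers}

The double branched cover of a non-split alternating link is an $L$-space \cite{OS05}. A link is \textbf{almost alternating} if it has a diagram that becomes alternating after one crossing change \cite{Ada}. For convenience we include the alternating links. Changing one crossing already produces a large class.
\begin{itemize}
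\item It contains all but five of the non-alternating knots with at most eleven crossings and links with at most ten \cite{Ada}.
\item It contains the Montesinos links \cite{AK}, whose covers include the Seifert rational homology spheres over $S^2$.
\item Up to mutation, it contains every link of Turaev genus one \cite{AL}.
\end{itemize}
Both $L$-spaces and non-$L$-spaces occur among the covers. For example, the Poincar\'e sphere and $\Sigma(2,3,7)$ belong to the class.

Beyond graph manifolds, the equivalence between taut foliations and non-$L$-spaces has been verified in particular families. These include the covers of closed $3$-braids \cite{Rob,Bal} and a large part of the hyperbolic census \cite{Dun}. See \cite{Nie,SZ} for recent work on surgeries on positive braid closures and two-bridge links. To our knowledge, the almost alternating case was open.

\subsection{Notation}

\begin{itemize}
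\item A \textbf{network} is a plane graph $H$ with two terminals $s\ne t$ on its outer face, such that the graph $G$ obtained by adding an edge $e_0=st$ is $2$-connected. It is \textbf{reduced} if $s$ and $t$ are not adjacent in $H$ and no single edge of $H$ separates them. We write $N(s)$ and $N(t)$ for their sets of neighbors in $H$.
\item Given \textbf{conductances} $c_e\in\Q\cup\{\infty\}$ on the edges of a plane graph, we obtain a link by placing a rational tangle at each vertex of the medial graph. The values $0$ and $\infty$ correspond to deleting and contracting $e$, and $\pm1$ to the two crossings. If all $c_e$ equal $1$, the link is alternating.
\item $Y(H,m)$ is the double branched cover of the link with $c_e=1$ on $H$ and $c_{e_0}=-m$. As $m$ varies, these are the Dehn fillings of the double branched cover $M(H)$ of an alternating tangle. The case $m=1$ is the almost alternating one.
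\item A \textbf{pair} $(h,\varphi)$ on $H$ consists of a real function $h$ on the vertices with $h(t)=0$, and a flow $\varphi$ from $s$ to $t$, that is, an antisymmetric function on directed edges with zero divergence away from the terminals. For a directed edge $e$ we put $z_e=h(\mathrm{tail})-h(\mathrm{head})$. The \textbf{voltage} is $q=h(s)$, and the \textbf{current} $p$ is the net flow out of $s$.
\item A pair is \textbf{harmonic} if $\varphi_e=z_e$ for all $e$. Such a pair is unique up to scale, and $C=p/q$ is the \textbf{effective conductance} of $H$. The manifold $Y(H,m)$ has positive first Betti number exactly when $m=C$.
\end{itemize}

\subsection{Results}

\begin{thmintro}[Almost alternating links]\label{thm:A}
Let $Y$ be the double branched cover of an almost alternating link, and assume that $Y$ is irreducible. Then $Y$ carries a cooriented taut foliation if and only if it is not an $L$-space.
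\end{thmintro}

Mutation does not change the double branched cover, so \cite{AL} gives:

\begin{corintro}
The same equivalence holds for links of Turaev genus one.
\end{corintro}

Both conditions can be read off from the Tait graph.

\begin{defn}
A pair is \textbf{nearly harmonic} if it takes integer values and $|\varphi_e-z_e|\le1$ for every edge $e$. For a reduced network we define
\[
m_-=\inf_{q\ge2,\ p\ge0}\frac{p+1}{q-1},\qquad m_+=\sup_{q\ge0}\frac{p-1}{q+1},
\]
where $(q,p)$ ranges over the voltages and currents of nearly harmonic pairs.
\end{defn}

\begin{thmintro}[Network formula]\label{thm:C}
Let $H$ be a reduced network and let $m\in\Q\cup\{\infty\}$, $m\neq C$.
\begin{enumerate}
\item If $m\notin(m_-,m_+)$, then $Y(H,m)$ is an $L$-space.
\item If $m\in(m_-,m_+)$, then $Y(H,m)$ is not an $L$-space. It carries a cooriented taut foliation, unless $m=1$ and it is reducible.
\end{enumerate}
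\end{thmintro}

\begin{ex}
Let $H$ consist of two disjoint paths from $s$ to $t$, of lengths $a_1,a_2\geq2$. At voltage $q$, the $i$-th path carries a current of at most $\lfloor q/a_i\rfloor+1$. Writing $Q=q+1$, we find
\[
m_+=\sup_{Q\ge1}\frac{p_1+p_2+1}{Q},
\]
where $p_i$ is the largest integer with $p_i/Q<1/a_i$. This is the Jankins--Neumann inequality.
\end{ex}

\begin{ex}
Suppose that $\dist(s,t)=d\ge2$ and that $H$ contains $k\ge2$ edge-disjoint paths from $s$ to $t$. The distance function and the union of the paths give nearly harmonic pairs with $(q,p)=(d,0)$ and $(0,k)$. So $(m_-,m_+)$ contains $\big(\frac1{d-1},\,k-1\big)$.
\end{ex}

Every positive rational conductance is realized by a series-parallel network. The theorems therefore apply when the edges of $H$ carry arbitrary positive conductances. If $G$ is $3$-connected and all the rational tangles are long, the resulting manifolds are hyperbolic, with volume growing with the size of $G$.

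The proof has three ingredients.
\begin{enumerate}
\item By the theorem of Rasmussen and Rasmussen \cite{RR}, a non-$L$-space filling is witnessed by a gap in the Turaev torsion. A spanning tree expansion converts the gap into a nearly harmonic pair.
\item The pair tiles a rectangle as in \cite{BSST}, and the tiling defines a foliation with almost the right boundary slopes. We perturb it so as to gain one unit at each side of each tile. This perturbation is inspired by the interleaving argument of Calegari and Walker \cite{CW}.
\item Two such foliations, erring in opposite directions, must be transverse to a common flow. We arrange this by a combinatorial argument, whose only obstruction turns out to be a reducing sphere. The ziggurat of the flow then contains the desired slope in its interior.
\end{enumerate}

\subsection{Further directions}

\paragraph{Left orders.} We prove nothing about left-orderability, and the $L$-space conjecture remains open in general. It would be interesting to build actions on $\R$ directly from nearly harmonic pairs.

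\paragraph{Several negative edges.} Every link has a Tait graph with conductances $\pm1$, but our argument uses that a single edge is negative. Diagrams with a definite Goeritz form are a natural next case.

\subsection{Organization of the article}

Part~\ref{part:found} collects what we need about networks and ziggurats. Part~\ref{part:dict} passes from Floer homology to pairs, and from pairs to foliations. Part~\ref{part:proofs} proves Theorems~\ref{thm:A} and~\ref{thm:C}.

\part{Foundations}\label{part:found}

\section{Planar networks}

\subsection{Moves and duality}\label{sec:moves}

We use the usual dictionary between diagrams and Tait graphs. The following operations preserve the double branched cover:
\begin{itemize}
\item flipping a subgraph attached at two vertices (mutation);
\item deleting two parallel edges of conductances $1$ and $-1$, or contracting two such edges that form a cut (flypes and the second Reidemeister move);
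\item exchanging a triangular face with conductances $(1,1,-1)$ for a star, in which the edge to each vertex has the negative of the conductance of the opposite side (the third Reidemeister move).
\end{itemize}
The cover is the connected sum of the covers associated with the blocks of the graph. A connected graph with positive conductances gives an $L$-space \cite{OS05}. When the conductances equal $1$, the order of its first homology is the number of spanning trees. In particular $Y(H,m)$ is an $L$-space for $m\le0$ and for $m=\infty$.

The \textbf{dual network} $H^*$ is the planar dual of $G$ with $e_0^*$ removed. Up to orientation, $Y(H^*,1/m)\cong Y(H,m)$. Pairs on $H$ correspond to pairs on $H^*$ with $z$ and $\varphi$ exchanged, hence with $q$ and $p$ exchanged. Duality preserves reducedness, inverts $C$, and gives $m_\pm(H^*)=1/m_\mp(H)$. It also exchanges $\dist(s,t)$ with the least number of edges separating $s$ from $t$.

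A reduced network has a nearly harmonic pair with $(q,p)=(2,0)$, and dually one with $(q,p)=(0,2)$. For the first, take $\varphi=0$ and $h=1$ away from the terminals. Together with large integral harmonic pairs, these show that
\begin{equation}\label{eq:basic}
m_-\le\min(1,C),\qquad \max(1,C)\le m_+.
\end{equation}

\subsection{Bipolar orientations}

An orientation of $H$ is \textbf{bipolar} if it is acyclic, $s$ is its only source and $t$ is its only sink. In that case the incoming edges at each vertex are consecutive, and each face of $G$ other than the two adjacent to $e_0$ is bounded by two directed paths. A pair is \textbf{compatible} with the orientation if $z_e\ge0$ and $\varphi_e\ge0$ on every directed edge, and \textbf{positive} if all these inequalities are strict. Positive pairs exist.

We always direct the edges in the support of a flow along the flow. The flow is \textbf{acyclic} if its support has no directed cycle.

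\begin{lem}[Extension]\label{lem:ext}
Let $\varphi$ be an acyclic flow with $p>0$. Suppose that the vertices of its support are linearly ordered so that $\varphi$ runs forwards. Then the order extends to all vertices so that directing every edge forwards gives a bipolar orientation.

If $\dist(s,t)\geq3$, and all vertices of $N(s)$ precede all vertices of $N(t)$ within the support, the extension can be chosen with the same property.
\end{lem}

\begin{proof}
Call a path an \emph{ear} if its ends are distinct and already placed in the order, and its interior vertices are not. Since $G$ is $2$-connected, every edge from a placed vertex to an unplaced one begins an ear. Insert the interior vertices of an ear, in order, between its ends, and repeat. Each vertex other than $s$ and $t$ then has an earlier and a later neighbor.

For the second claim, we first treat the unplaced neighbors of $s$. Take an ear from $s$ through such a vertex. If its interior meets $N(t)$, end it by going from the first such vertex directly to $t$, and place that vertex just before $t$. Place the other interior vertices just after $s$. Once $N(s)$ is placed, treat the unplaced neighbors of $t$ using ears that end at $t$, and place their interiors just before $t$. Then continue arbitrarily.
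\end{proof}

Let $\varphi$ be an acyclic integer flow with $p>0$. Give each edge of its support the \textbf{weight} $\varphi_e-1\geq0$. For $v$ in the support, let $\alpha(v)$ be the largest weight of a directed path from $s$ to $v$, and $\beta(v)$ the largest weight of a directed path from $v$ to $t$. We write $\ell(\varphi)=\alpha(t)=\beta(s)$.

\begin{lem}\label{lem:weight}
\begin{enumerate}
\item If there is a nearly harmonic pair with voltage $q$ and current $p>0$, there is an acyclic integer flow with current $p$ and $\ell\le q$.
\item An acyclic integer flow $\varphi$ with $p>0$ is part of an integral pair of voltage $\ell(\varphi)$ which is compatible with a bipolar orientation and satisfies $\varphi_e\le z_e+1$ on every edge.
\end{enumerate}
\end{lem}

\begin{proof}
For the first item, subtract directed cycles from the flow. The inequality $\varphi_e-1\le z_e$ persists on the support, and we sum it along a path.

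For the second, put $h=\beta$ on the support. Order the support by decreasing $h$, breaking ties along the flow, and apply Lemma~\ref{lem:ext}. Give each new vertex the value of the last support vertex that precedes it.
\end{proof}

\section{Ziggurats}

Let $N$ be a compact, connected, oriented $3$-manifold whose boundary consists of $n\geq3$ tori. Let $\Phi$ be a smooth, nonsingular, nonwandering flow on $N$, tangent to $\partial N$. Assume that on each boundary torus it has a closed orbit and no Reeb annulus, and frame the torus so that the flow has slope $+\infty$. The ziggurat $\Zg(\Phi)\subset\R^n$ is the set of boundary multislopes of the foliations positively transverse to $\Phi$. By \cite{MZ}, one obtains the same set using topological foliations that are topologically transverse to $\Phi$.

We need the box-convexity and Dehn filling theorems of \cite{MZ}. They rest on the correspondence between foliations and pairs of contact structures \cite{Mas}.

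\begin{thm}[Massoni--Zung]\label{thm:MZ}
\begin{enumerate}
\item If $\mathbf r,\mathbf r'\in\Zg(\Phi)$ and $\mathbf r\le\mathbf s\le\mathbf r'$ in every coordinate, then $\mathbf s\in\Zg(\Phi)$.
\item Every rational point in the interior of $\Zg(\Phi)$ is realized by a foliation transverse to $\Phi$ which meets $\partial N$ in foliations by circles.
\end{enumerate}
\end{thm}

A foliation transverse to a nonwandering flow is taut. Capping off the circles in the second item therefore gives a cooriented taut foliation of the Dehn filling.

\part{From Floer homology to foliations}\label{part:dict}

\section{Gaps in the Turaev torsion}

The goal of this section is the following.

\begin{prop}\label{prop:floer}
Let $H$ be a network and $m>C$. If $Y(H,m)$ is not an $L$-space, there is a nearly harmonic pair with $q\ge0$ and $p-1>m(q+1)$.
\end{prop}

\subsection{The Rasmussen--Rasmussen theorem}

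Let $M$ be a rational homology solid torus, let $\iota:H_1(\partial M)\to H_1(M)$ be induced by inclusion, and let $\omega:H_1(M)\to\Z$ be a surjection. Expand the Turaev torsion as a series $\tau=\sum a_x[x]$, with $a_x=0$ for $\omega(x)\ll0$ and $a_x=1$ for $\omega(x)\gg0$. Let $S\subset H_1(M)$ be its support, and put
\[
\mathcal D=\{\delta\in H_1(\partial M)\mid \omega(\iota\delta)>0,\ \ \iota\delta=x-y\text{ for some }x\notin S,\ y\in S\}.
\]

\begin{thm}[{\cite[Section 1]{RR}}]\label{thm:RR}
Suppose that $M$ has at least two $L$-space fillings. Then every $a_x$ is $0$ or $1$. If $\mathcal D=\varnothing$, every filling other than the longitudinal one is an $L$-space. Otherwise the $L$-space slopes form a closed interval, whose endpoints are the slopes of elements of $\mathcal D$.
\end{thm}

\subsection{A spanning tree expansion}

We apply this to $M=M(H)$, using Greene's Heegaard diagram for a double branched cover \cite{Gr1,Gr2}. It gives a generator $x_v$ for each vertex, with $x_t=1$, and a relator for each vertex other than $t$. The lift of a crossing arc at $e_0$ meets the attaching circle of $s$ once and misses the others. Omitting that circle gives a diagram for $M$.

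Explicitly, for a directed edge $d$ from $v$ to $w$ put $\kappa_d=x_w^{-1}x_v$. Let $r_v$ be the product of the $\kappa_d$ over the edges of $H$ leaving $v$, in counterclockwise order. At $s$, we start just after $e_0$. Then
\[
\pi_1(M)=\langle x_v\ (v\ne t)\mid r_v\ (v\ne s,t)\rangle .
\]
The classes $\mu=x_s$ and $\lambda=r_s$ come from a basis of $H_1(\partial M)$, and $Y(H,m)$ is the filling along $\lambda-m\mu$. From now on we write homology additively and omit $\iota$. We normalize $\omega$ so that $v\mapsto\omega(x_v)$ is a harmonic potential with positive voltage. Then $\omega(\lambda)=C\,\omega(\mu)>0$.

\begin{lem}\label{lem:states}
\begin{enumerate}
\item $S+\mu\subset S$ and $S+\lambda\subset S$.
\item Any two elements of the support of $(1-[\mu+\lambda])\tau$ differ by $\sum_{e\in H}\eps_e\kappa_e$, with $\eps_e\in\{-1,0,1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a word $\gamma$, let $A_\gamma$ be the square Fox matrix over $\Z[H_1(M)]$ whose rows come from the relators and from $\gamma$. Up to a trivial unit, $\det A_\gamma=(1-[\gamma])\tau$; see \cite{Tur}.

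A factor $x_w^{-1}x_v$ contributes a monomial to column $v$, and minus the same monomial to column $w$. So for $\gamma=x_s$, $r_s$ and $x_sr_s$, the matrix $A_\gamma$ is a Laplacian with monomial weights on directed edges. By the matrix-tree theorem, its determinant is a sum of monomials, one for each spanning tree directed towards $t$. The coefficients of $(1-[\gamma])\tau$ thus have a common sign. Their sum is positive because $\omega(\gamma)>0$. Taking $\gamma=x_s$ and $\gamma=r_s$ proves the first item.

For the second item, we compute the weights when $\gamma=x_sr_s$. In this case the trees are the spanning trees of $G$. For a directed edge $d$, let $d^-$ and $d^+$ be the faces of $G$ just before and just after $d$, going counterclockwise around its tail. The relators say that $\kappa$ is an $H_1(M)$-valued flow on $H$. By planarity there are classes $y_f\in H_1(M)$, indexed by the faces, such that
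\[
\kappa_d=y_{d^+}-y_{d^-}\qquad\text{for every directed edge $d$ of $H$.}
\]
Suppose that $r_v$ starts at the face $f$. The weight of an edge $d$ from $v$ to $w$ is then the class $y_{d^-}-y_f-x_w=y_{d^+}-y_f-x_v$. After multiplying each row by a unit, the weight of $d$ becomes $[y_{d^+}]$. The same holds in the row of $\gamma=x_sr_s$, including for the edge $d_0$ from $s$ to $t$ along $e_0$. So a tree $T$ contributes the class $\sum_{d\in T}y_{d^+}$.

The edges outside $T$ form a spanning tree of the dual graph, which we root at $d_0^-$. For $e\notin T$, let $f_T(e)$ be the endpoint of $e^*$ farther from the root. For $e\in T$, with direction $d$, let $f_T(e)=d^+$. Each face other than the root occurs exactly once in the first family. Hence, up to a constant, $T$ contributes $\sum_{e\in G}y_{f_T(e)}$.

We have $f_T(e_0)=d_0^+$ whether or not $e_0$ lies in $T$. For $e\in H$, the face $f_T(e)$ is one of the two faces adjacent to $e$, and their classes differ by $\pm\kappa_e$. This proves the second item.
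\end{proof}

\subsection{Proof of Proposition~\ref{prop:floer}}

The $L$-space slopes of $M$ include $\infty$ and all nonpositive slopes, but neither $m$ nor $C$. By Theorem~\ref{thm:RR}, some $\delta\in\mathcal D$ has slope in $(m,\infty]$. Since $m>C$ and $\omega(\delta)>0$, we have
\[
\delta=P\mu-Q\lambda=x-y,\qquad P>mQ\ge0,\quad x\notin S,\quad y\in S.
\]
Add $\mu+\lambda$ to $x$ for as long as it stays outside $S$, and subtract $\mu+\lambda$ from $y$ for as long as it stays inside $S$. Both processes terminate. They increase $P$ and decrease $Q$. At the end $Q\ge1$, since otherwise Lemma~\ref{lem:states}(1) would give $x\in S$. We still have $P>mQ$.

Now $x+\mu+\lambda$ and $y$ both lie in the support of $(1-[\mu+\lambda])\tau$. Put $p=P+1$ and $q=Q-1$. By Lemma~\ref{lem:states}(2),
\[
p\mu-q\lambda=\sum_{e\in H}\eps_e\kappa_e\quad\text{in }H_1(M).
\]
So there are integers $h(v)$, with $h(s)=q$ and $h(t)=0$, such that
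\[
p\,x_s=\sum_v h(v)\,r_v+\sum_e\eps_e\kappa_e=\sum_e(z_e+\eps_e)\kappa_e
\]
in the free abelian group on the $x_v$, $v\neq t$. This says that $\varphi_e=z_e+\eps_e$ is a flow with current $p$. The pair $(h,\varphi)$ is nearly harmonic, $q\geq0$, and $p-1>m(q+1)$. \qed

\section{The flow of a bipolar orientation}\label{sec:flow}

In this section and the next, $H$ is a reduced network with a fixed bipolar orientation. We draw $s$ at the top and $t$ at the bottom.

\subsection{Four polyhedra}

Remove from $S^3$ a small ball around each vertex of the medial graph of $G$. Let $M_G$ be the double cover of the rest, branched over the remaining arcs. It has a boundary torus $T_e$ for each edge $e$ of $G$, and $Y(H,m)$ is a Dehn filling of $M_G$.

The projection sphere cuts the base into two mirror copies of a polyhedron $P$. It has a black face for each vertex of $G$, a white face for each face of $G$, and a square for each edge of $G$. Thus $M_G$ is a union of four copies $P_\eps$, indexed by $\eps=(\eps_1,\eps_2)\in\{\pm1\}^2$. Crossing a white face changes $\eps_1$, and crossing a black face changes $\eps_2$. The four squares of $e$ make up $T_e$.

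Write $P=\Delta\times[0,1]$. Here $\Delta\times\{1\}$ is the square of $e_0$, and $\partial\Delta\times[0,1]$ consists of the four faces adjacent to it. Every square has its black sides at the top and the bottom.

The universal cover of $T_e$ is a grid of squares, which we call \textbf{cells}. We draw it so that a cell of type $\eps$ appears reflected horizontally if $\eps_1=-1$, and vertically if $\eps_2=-1$. Consider a line moving right and down, which crosses $i$ vertical and $j$ horizontal walls. Its \textbf{modulus} is $\lim j/i\in[0,\infty]$.

After possibly taking the mirror image, filling along the slope of modulus $c$ inserts the tangle of conductance $c$ if $e\in H$. It inserts the tangle of conductance $-c$ if $e=e_0$. The sign changes because the top and the bottom of $\Delta\times[0,1]$ have opposite boundary orientations. The conductance orients the circle of slopes in the same way on all boundary tori.

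\subsection{The branched surface}

In $\Delta\times\{0\}$, join the center of the square of each $e\in H$ to the centers of the two black and two white faces adjacent to it. When one of these faces lies in $\partial\Delta\times[0,1]$, we stop the arc on $\partial\Delta$. Call the resulting graph $\Theta$. Let $B\subset M_G$ be the union of the four copies of $\Theta\times[0,1]$.

The sectors of $B$ are disks. For each endpoint $v$ of an edge $e\in H$ there are two sectors $(e,v)$, one for each value of $\eps_1$. We coorient them to the right if $\eps_1=1$, and to the left otherwise. For each face $f$ adjacent to $e$ there are two sectors $(e,f)$, one for each value of $\eps_2$. We coorient them upwards if $\eps_2=1$, and downwards otherwise.

Around each interior vertex of $\Theta$, the coorientation switches between clockwise and counterclockwise exactly twice. At the center of a black or white face, this holds because the orientation is bipolar. So $B$ smooths to a cooriented branched surface. Its branch locus consists of disjoint arcs, and along each of them one stack of sectors meets another. There are no triple points. Branched surfaces of this kind were used in \cite{Zun} to parametrize transverse foliations.

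\begin{lem}\label{lem:product}
Every complementary region of $B$ is a product sutured manifold $D^2\times I$.
\end{lem}

\begin{proof}
The regions correspond to the edges of $P$, that is, to the corners $(v,f)$ of $G$. Each region is a ball, made of four pieces arranged around that edge. It suffices to show that the sectors whose coorientation points into the ball form a connected surface. The same then holds for the outward sectors, by the symmetry $\eps\mapsto-\eps$.

If the corner is adjacent to $e_0$, there are two inward sectors, and they meet along a branch arc. Otherwise the corner lies between two edges $e,e'$ of $H$. Up to reflection and duality, $v$ is the top vertex of $f$, and $e$ lies to the left of $e'$. The inward sectors are
\[
(e,v)\text{ with }\eps_1=1,\qquad (e,f)\text{ and }(e',f)\text{ with }\eps_2=1,\qquad (e',v)\text{ with }\eps_1=-1.
\]
Consecutive sectors in this list meet along a branch arc.
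\end{proof}

\begin{lem}\label{lem:flow}
There is a smooth, nonsingular, volume preserving flow $\Phi$ on $M_G$, tangent to the boundary, with the following properties.
\begin{enumerate}
\item Every lamination fully carried by $B$ extends to a foliation positively transverse to $\Phi$.
\item On each boundary torus, $\Phi$ has no Reeb annulus, and has a closed orbit whose slope is not one of the slopes of modulus in $[0,\infty]$.
\end{enumerate}
\end{lem}

\begin{proof}
On each torus $T_e$, the four circles along which the squares are glued are closed transversals to $B$. Resolving the crossing of a horizontal one with a vertical one gives a simple closed transversal that moves right and up.

Choose an $I$-fibered neighborhood $N(B)$, and product structures on the complementary regions, so that these resolved curves are unions of fibers. The fibers fit together into the orbits of a smooth flow. The first item holds, by filling the complement of a lamination with products. The train track $B\cap T_e$ fully carries a foliation by circles, and the flow is transverse to it. So there is no Reeb annulus, and the second item holds.

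It remains to make the flow preserve a volume. Every sector is crossed by one of the gluing circles. Choose an area form on $B$ for which the area of each sector is the number of these crossings. A closed transversal leaves each complementary region as often as it enters it, so the top and the bottom of each region have the same area. By Moser's theorem we can change the product structure in the interior of the region so that it preserves area. The flow then has an invariant transverse area form, hence an invariant volume.
\end{proof}

\section{Billiards in a tiled rectangle}

\subsection{Foliations from tilings}

A positive pair determines a tiling of $[0,p]\times[0,q]$ by rectangles $R_e$, $e\in H$, of width $\varphi_e$ and height $z_e$ \cite{BSST}. A vertex $v$ corresponds to a horizontal segment at height $h(v)$, and a face of $G$ to a vertical segment. Let $X_1,X_2$ be the coordinates, and put
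\[
U_\eps=\eps_1X_1+\eps_2X_2 .
\]

To specify a lamination fully carried by $B$, we assign an interval to each sector, and glue the two stacks of intervals along each branch arc by an increasing homeomorphism. There are no relations to check, since $B$ has no triple points.

We assign to each sector the corresponding side of $R_e$. Along a branch arc through a black or white face, both stacks make up the same segment of the tiling, and we glue by the identity. Along the branch arc over the square of $e$ in $P_\eps$, each stack consists of two adjacent sides of $R_e$. The function $U_\eps$ identifies both stacks with one interval $I_{e,\eps}$. We may glue by any increasing homeomorphism $g_{e,\eps}$ of this interval.

On $T_e$, for $e\in H$, the cells are now reflected copies of $R_e$. In each cell, $U_\eps$ increases to the right and upwards. The leaves become \textbf{rays} that move right and down. A ray that enters a cell of type $\eps$ with $U_\eps=u$ leaves it with $U_\eps=g_{e,\eps}(u)$.

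On $T_{e_0}$, the cells are copies of the whole rectangle. A ray crosses a cell by passing from tile to tile according to the same rule. If all the $g_{e,\eps}$ are the identity, the moduli are $\varphi_e/z_e$ on $T_e$ and $p/q$ on $T_{e_0}$.

\subsection{Gaining one unit at each wall}

\begin{prop}\label{prop:gain}
Let $(h,\varphi)$ be an integral pair compatible with the orientation.
\begin{enumerate}
\item Suppose that $\varphi_e\ge z_e-1$ for all $e$, and $q\ge2$. Then there is a foliation transverse to $\Phi$ with modulus $>1$ on every $T_e$, $e\in H$, and modulus $\le\frac{p+1}{q-1}$ on $T_{e_0}$.
\item Suppose that $\varphi_e\le z_e+1$ for all $e$, and $p\ge2$. Then there is a foliation transverse to $\Phi$ with modulus $<1$ on every $T_e$, $e\in H$, and modulus $\ge\frac{p-1}{q+1}$ on $T_{e_0}$.
\end{enumerate}
\end{prop}

\begin{proof}
The two items are exchanged by swapping $X_1$ and $X_2$, so we prove the first.

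\medskip\noindent
\emph{Step 1: the construction.} Fix a positive pair $(h',\varphi')$, and small numbers $0<\eta\ll\delta\ll1$. We use the tiling of the positive pair $(h+\delta^2h',\,\varphi+\delta\varphi')$. All its corners lie within $O(\delta)$ of $\Z^2$. The symbols $z_e,\varphi_e,p,q$ still refer to the integral pair.

In the copy of type $\eps$, we call the lines
\[
U_\eps\in2\Z+\tfrac12\eps_1\eps_2
\]
\textbf{rails}. They stay away from the corners.

If $z_e=0$, let $g_{e,\eps}$ be the identity. The tile is then much wider than it is tall, so the modulus on $T_e$ exceeds $1$.

If $z_e\ge1$, let $g_{e,\eps}$ fix the values of the rails. These values cut $I_{e,\eps}$ into subintervals. On each subinterval, let $g_{e,\eps}$ move every point at distance at least $\eta$ from the upper end to within $\eta$ of the lower end.

Now unfold any boundary torus, and add an integer constant to $U_\eps$ in each cell so that the resulting function $U$ jumps by $O(\delta)$ across each wall. The constants of adjacent cells differ by an even integer. Hence the rails of two adjacent cells lie at $2\Z+\frac12$ and $2\Z-\frac12$, in some order. After a ray has crossed $i$ vertical and $j$ horizontal walls, we have
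\begin{equation}\label{eq:U}
U=i\varphi_e-jz_e+O(1)\ \text{ on }T_e,\qquad U=ip-jq+O(1)\ \text{ on }T_{e_0}.
\end{equation}

\medskip\noindent
\emph{Step 2: the outer torus.} A ray does not cross a rail inside a cell, since every $g_{e,\eps}$ fixes the rails. Let $\rho$ be the highest rail at or below the ray in its current cell. At each wall, $\rho$ decreases by at most $1$. By \eqref{eq:U},
\[
ip-jq\ge-(i+j)-O(1).
\]
So the modulus is at most $(p+1)/(q-1)$.

\medskip\noindent
\emph{Step 3: the inner tori.} Let $z_e\ge1$. We follow a ray for which $\rho$ decreases by exactly $1$ at each wall. In a given cell, let $u_0$ be the least value of $U$. It is attained at the lower left corner, and lies within $O(\delta)$ of an integer. We claim that the ray can be chosen to enter every cell in one of two ways:
\begin{itemize}
\item[(a)] with $U=\rho+1+O(\delta)$;
\item[(b)] through the top side, within $\eta$ of the upper left corner.
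\end{itemize}
Start with a ray as in (b).

In both cases the entry point is at distance more than $\eta$ from the upper end of its subinterval. In case (b), this uses that the width of the tile is much larger than $\eta$. Also, $u_0\le\rho+\frac12+O(\delta)$ in both cases. In case (a) this holds because $u_0\le U$. In case (b) it holds because $U\le\rho+\frac32+O(\delta)$ and $z_e\geq1$.

The ray therefore leaves the cell with $U$ within $\eta$ of $\max(\rho,u_0)$. If $u_0<\rho$, it enters the next cell as in (a), just one unit above the rail $\rho-1$. Otherwise $u_0=\rho+\frac12+O(\delta)$. The ray then leaves through the bottom side next to the lower left corner, and enters the cell below as in (b). The highest rail below it is again $\rho-1$. This proves the claim.

By \eqref{eq:U}, we get $i\varphi_e-jz_e=-(i+j)+O(1)$. So the modulus is
\[
\frac{\varphi_e+1}{z_e-1}>1,
\]
which is to be read as $\infty$ when $z_e=1$.
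\end{proof}

\begin{prop}[Filling criterion]\label{prop:crit}
Let $m>0$ be rational. Suppose that two integral pairs are compatible with the same bipolar orientation, and that
\begin{itemize}
\item the first satisfies $\varphi_e\ge z_e-1$ for all $e$, and $p+1<m(q-1)$;
\item the second satisfies $\varphi_e\le z_e+1$ for all $e$, and $p-1>m(q+1)$.
\end{itemize}
Then $Y(H,m)$ carries a cooriented taut foliation.
\end{prop}

\begin{proof}
Proposition~\ref{prop:gain} gives two foliations transverse to $\Phi$. The first has conductance $>1$ on each $T_e$, $e\in H$, and conductance $>-m$ on $T_{e_0}$. The second satisfies the opposite strict inequalities.

By Lemma~\ref{lem:flow}(2), the slope of $\Phi$ does not lie in the relevant intervals. So on these intervals the coordinates of $\Zg(\Phi)$ are monotone functions of the conductance, in the same sense on all tori. By Theorem~\ref{thm:MZ}(1), the multislope with conductances $(1,\dots,1,-m)$ lies in the interior of $\Zg(\Phi)$. We conclude by Theorem~\ref{thm:MZ}(2).
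\end{proof}

\part{Finding a common flow}\label{part:proofs}

\section{The network formula}

We first prove Theorem~\ref{thm:C}, except for the existence of a foliation when $m=1$. That case follows from Theorem~\ref{thm:A}, whose proof is given in the next section.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $Y(H,m)$ is not an $L$-space, so that $0<m<\infty$. By duality we may assume that $m>C$. Proposition~\ref{prop:floer} gives $m<m_+$, and \eqref{eq:basic} gives $m>m_-$. This proves the first item.

Now let $1<m<m_+$. By Lemma~\ref{lem:weight}, some bipolar orientation is compatible with a pair as in the second condition of Proposition~\ref{prop:crit}. For the first condition, take $\varphi=0$, $h(s)=2$, and $h=1$ away from the terminals. Since $s$ and $t$ are not adjacent, this pair is compatible with every bipolar orientation, and it satisfies $p+1=q-1$. So $Y(H,m)$ carries a cooriented taut foliation, and is not an $L$-space. The case $m_-<m<1$ is dual.

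Finally, suppose that $m_-<1<m_+$. By Theorem~\ref{thm:RR}, the $L$-space slopes form an interval containing the negative slopes. This interval misses the slopes just above and just below $1$, so it also misses $1$.
\end{proof}

\section{Almost alternating links}

At $m=1$, the pair of voltage $2$ used above just fails to satisfy the strict inequality. We replace it by a pair of voltage $3$. Such a pair is no longer compatible with every bipolar orientation, so the other pair has to be chosen with care.

\subsection{Uncrossing}

\begin{defn}
A network is \textbf{exceptional} if it has distinct vertices $a,b\notin\{s,t\}$ such that it is the union of an edge $sa$, an edge $bt$, and three connected subgraphs $H_{sb}\ni s,b$, $\ H_{at}\ni a,t$ and $H_{ab}\ni a,b$. These five pieces are required to meet only at the vertices named in their labels.
\end{defn}

\begin{lem}[Uncrossing]\label{lem:uncross}
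Let $H$ be a network with $\dist(s,t)\ge3$ which is not exceptional. Suppose that it carries an acyclic integer flow with $\ell\le p-3$. Then the hypotheses of Proposition~\ref{prop:crit} hold with $m=1$.
\end{lem}

\begin{proof}
The first pair will be $(k,0)$, where $k(s)=3$ and $k$ drops by $0$ or $1$ along each directed edge. For the second pair we need $p\ge q+3$.

Call an acyclic integer flow \emph{good} if $\ell\le p-3$. Choose a good flow $\varphi$ with $p$ minimal, and put $q=p-3$. Subject to this, choose $\varphi$ to minimize
\[
\Psi(\varphi)=\sum_{\substack{\mathrm{head}(e)\in N(s)\\ \mathrm{tail}(e)\ne s}}\varphi_e\ +\sum_{\substack{\mathrm{tail}(e)\in N(t)\\ \mathrm{head}(e)\ne t}}\varphi_e ,
\]
where the sums run over the directed edges of the support. Throughout, $a$ and $b$ denote vertices of the support lying in $N(s)$ and $N(t)$ respectively. A \emph{directed path} is one in the support.

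\medskip\noindent
\emph{Step 1: consequences of minimality.} For each $a$, there is an edge $e_a$ from $s$ to $a$ with
\[
\varphi(e_a)=\alpha(a)+1 .
\]
Otherwise, a heaviest path from $s$ to $a$ has at least two edges, and any edge $e=sa$ has $\varphi_e\le\alpha(a)$. Move one unit of flow from that path to $e$. The old function $\alpha$ still increases by at least the weight along every edge of the new support, so $\ell$ does not increase. But $\Psi$ decreases, a contradiction. Likewise, for each $b$ there is an edge $e_b$ from $b$ to $t$ with $\varphi(e_b)=\beta(b)+1$.

If there is a directed path from $b$ to some $a$, then
\begin{equation}\label{eq:tight}
\alpha(b)+\beta(b)=q .
\end{equation}
Otherwise we could move one unit from a directed path $b\to a\to t$ to $e_b$. This keeps the flow good and decreases $\Psi$.

We call $(a,b)$ \emph{crossed} if
\begin{itemize}
\item[(i)] there is a directed path from $b$ to $a$, or
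\item[(ii)] $\alpha(a)+\beta(b)>q$.
\end{itemize}

\medskip\noindent
\emph{Step 2: the case without crossed pairs.} Put $h=\beta$ on the vertices that can be reached by a directed path from some $b$, and $h=q-\alpha$ on the rest of the support. Then $h(s)=q$, $h(t)=0$, and $z_e\ge\varphi_e-1$ on the support. Since (i) and (ii) never occur,
\[
h(a)=q-\alpha(a)\ge\beta(b)=h(b)\qquad\text{for all $a$ and $b$.}
\]
Order the support by decreasing $h$. Within each level, list first the vertices that have a directed path to some $a$, and break the remaining ties along the flow. The flow runs forwards in this order, and every $a$ precedes every $b$.

By Lemma~\ref{lem:ext}, the order extends to a bipolar one in which $N(s)$ precedes $N(t)$. Extend $h$ monotonically, as in Lemma~\ref{lem:weight}. This gives the second pair. For the first, set $k=2$ on the vertices after $s$, up to and including the last vertex of $N(s)$. Set $k=1$ on the later vertices other than $t$.

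\medskip\noindent
\emph{Step 3: the shape of the flow at a crossed pair.} Let $(a,b)$ be crossed. In both cases there is no directed path from $a$ to $b$. Decompose $\varphi$ into $p$ directed paths from $s$ to $t$. None of them uses both $e_a$ and $e_b$. If $n$ of them use neither, then
\[
\alpha(a)+\beta(b)=q+1-n .
\]
In case (ii), this forces $n=0$.

In case (i), we may choose the decomposition so that one path passes through $b$ and then $a$. Thus $n\ge1$. On the other hand, $\alpha(a)\ge\alpha(b)=q-\beta(b)$ by \eqref{eq:tight}. So $n=1$ and $\alpha(a)=\alpha(b)$. Let $\sigma$ be the part of this path between $b$ and $a$.

Let $\mathcal U$ be the set of vertices with a directed path to $b$, and $\mathcal L$ the set of vertices reached by a directed path from $a$. These sets are disjoint, with $s,b\in\mathcal U$ and $a,t\in\mathcal L$. The support consists of edges within $\mathcal U$, edges within $\mathcal L$, the edges $e_a$ and $e_b$, and in case (i) the path $\sigma$, which carries one unit. By Step~1,
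\[
N(s)\cap\mathcal L=\{a\},\qquad N(t)\cap\mathcal U=\{b\}.
\]
A \emph{connection} is a path $\gamma$ in $H$ from some $y\in\mathcal U$ to some $x\in\mathcal L$, with interior disjoint from $\mathcal U\cup\mathcal L$, other than the edges $e_a$ and $e_b$. Note that
\begin{equation}\label{eq:conn}
\alpha(y)+\beta(x)\le\alpha(b)+\beta(a).
\end{equation}

\medskip\noindent
\emph{Step 4: case (ii).} Suppose that there is a connection $\gamma$. Remove one unit along a directed path $y\to b\to t$ ending with $e_b$, and one unit along a directed path $s\to a\to x$ starting with $e_a$. Add one unit along $\gamma$. The new flow is acyclic, with current $p-1$.

Its paths through $e_a$ or $e_b$ have weight at most $q-1$. By \eqref{eq:conn}, its paths through $\gamma$ have weight at most
\[
(q-\beta(b))+(q-\alpha(a))=q-1 .
\]
So the new flow is good, contradicting the minimality of $p$.

Hence there is no connection, and $\{e_a,e_b\}$ cuts $H$ into two parts $H_{sb}$ and $H_{at}$. Put $k=2$ at $a$ and on $H_{sb}\setminus\{s,b\}$, and put $k=1$ at $b$ and on $H_{at}\setminus\{a,t\}$. Since $\dist(s,t)\ge3$, the function $k$ changes by at most $1$ along each edge.

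In any bipolar orientation, every edge lies on a directed path from $s$ to $t$. So the edges of $H_{at}$ at $a$ point away from $a$, and the edges of $H_{sb}$ at $b$ point towards $b$. Thus $(k,0)$ is compatible with every bipolar orientation. Lemma~\ref{lem:weight}(2) provides the second pair.

\medskip\noindent
\emph{Step 5: case (i).} Suppose that there is a connection $\gamma$ with $(y,x)\ne(b,a)$. If its interior meets $N(s)$, restart it from $s$ through the last such vertex. If its interior then meets $N(t)$, end it at $t$ through the first such vertex. We still have $(y,x)\neq(b,a)$.

Remove one unit along a directed path from $y$ to $x$ that contains $\sigma$, and add one unit along $\gamma$. The new flow is acyclic, with current $p$. By \eqref{eq:conn}, its paths through $\gamma$ have weight at most
\[
\alpha(b)+\beta(a)=\alpha(a)+\beta(a)\le q ,
\]
so it is good. The path $\sigma$ contributed at least $2$ to $\Psi$. The path $\gamma$ contributes $1$ if $y=b$ or $x=a$, and $0$ otherwise. This contradicts the minimality of $\Psi$.

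So every connection runs from $b$ to $a$. Let $H_{ab}$ consist of the edges $ab$, together with the components of $H\setminus(\mathcal U\cup\mathcal L)$ that are attached to both $\mathcal U$ and $\mathcal L$. It contains $\sigma$, and it is attached only at $a$ and $b$. The rest of $H\setminus\{e_a,e_b\}$ splits into a part containing $\mathcal U$ and a part containing $\mathcal L$. Thus $H$ is exceptional, contrary to our assumption.
\end{proof}

\subsection{Exceptional networks}

\begin{lem}\label{lem:exc}
If $H$ is exceptional, then $Y(H,1)$ has a connected summand which is an $L$-space other than $S^3$.
\end{lem}

\begin{proof}
The graph $G$ is a tetrahedron in which three edges have been replaced by the subgraphs $H_{sb}$, $H_{at}$ and $H_{ab}$. The edges $as$, $e_0$ and $tb$ are three consecutive crossings along one arc of the link. The middle crossing has been changed, so up to mirror image the arc passes over at all three.

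The two ends of the arc are diagonally opposite endpoints of the tangle of $H_{ab}$. Slide the arc so that it runs along the boundary of this tangle, passing over just one other strand. A circle enclosing the tangle and the arc now meets the link in two points.

The enclosed summand has Tait graph $H_{ab}$ together with one more edge $ab$. Its diagram is alternating, because the arc has a single overcrossing and both of its ends continue as they did in the alternating diagram. This graph is connected and has at least two spanning trees. So the double branched cover of the summand is an $L$-space with nontrivial first homology.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

An $L$-space has no cooriented taut foliation \cite{OS04,Bow,KR}. Conversely, let $Y$ be irreducible and not an $L$-space. If $b_1(Y)>0$, a cooriented taut foliation exists by Gabai's theorem \cite{Gab}. So assume that $Y$ is a rational homology sphere. We argue by induction on the number of crossings of an almost alternating diagram.

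\medskip\noindent
\emph{Step 1: reduction to a reduced network.} The diagram is connected, and its Tait graph has conductance $-1$ on one edge $e_0$ and $1$ on the others. The blocks that do not contain $e_0$ give $L$-space summands, and $e_0$ on its own gives $S^3$. Since $Y$ is irreducible and not an $L$-space, $Y\cong Y(H,1)$ for a network $H$.

If $H$ were not reduced, we could cancel $e_0$ against a parallel or series edge. The link would be alternating, and $Y$ would be an $L$-space. So $H$ is reduced. Also $C\ne1$, because $b_1(Y)=0$.

\medskip\noindent
\emph{Step 2: removing a tongue.} Suppose that $H$ contains both a path $s,a,t$ and a two-edge cut separating $s$ from $t$. We reduce the number of crossings by a move of the kind used in \cite{Tsu}.

After exchanging $s$ and $t$ if necessary, the cut consists of $sa$ and another edge $e'$. Since $G$ is $2$-connected, everything attached to the triangle $sat$ at $s$ lies on one side of the triangle. Whatever lies on the other side is attached only at $a$ and $t$, and we flip it across the edge $at$. The triangle is now a face.

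Replace it by a star with center $o$. The edges $os$, $ot$ and $oa$ have conductances $-1$, $-1$ and $1$. The edges $os$ and $e'$ form a cut and have opposite conductances, so we may contract both. The result is an almost alternating diagram with two fewer crossings and the same double branched cover. We conclude by induction.

\medskip\noindent
\emph{Step 3: the main case.} Otherwise, after passing to the dual network if necessary, $\dist(s,t)\ge3$. There is a nearly harmonic pair with $q\ge0$ and $p\ge q+3$. If $C>1$, take a large integral harmonic pair. If $C<1$, apply Proposition~\ref{prop:floer}. By Lemma~\ref{lem:weight}(1), there is an acyclic integer flow with $\ell\le p-3$.

The network is not exceptional. Otherwise Lemma~\ref{lem:exc} and irreducibility would make $Y$ an $L$-space. By Lemma~\ref{lem:uncross} and Proposition~\ref{prop:crit}, $Y$ carries a cooriented taut foliation. \qed

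\end{document}
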